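\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{Example}[theorem]{Example}
\newtheorem{Remark}[theorem]{Remark}

\begin{document}

\title{The Golod--Shafarevich inequality with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Golod--Shafarevich inequality from finite $p$-groups to all finite groups and all irreducible coefficient modules. In particular, if the augmentation ideal of a finite group needs $d\geq 14$ generators, then every presentation of the group has more than $d^2/4$ relations.

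With local conditions imposed, the same argument gives a criterion for a number field to have an infinite class field tower in which the degree of the field plays no role. We use it to show that, for a non-CM elliptic curve $E/\Q$ of rank at least $6$, the field $\Q(E[p])$ has an infinite $p$-class field tower for all but finitely many primes $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{}
Let $G$ be a nontrivial finite $p$-group, and let $d$ and $r$ be the dimensions of $H^1(G,\F_p)$ and $H^2(G,\F_p)$. The theorem of Golod and Shafarevich \cite{GS}, as sharpened by Gasch\"utz and Vinberg \cite{Ro,Vi}, says that
\begin{equation}\label{classical}
r>d^2/4 .
\end{equation}
This inequality is the standard tool for proving that a class field tower is infinite.

When $G$ is not a $p$-group, $H^1(G,\F_p)$ sees only the abelianization. The right substitutes for $d$ and $r$ are the ratios $\dim H^i(G,W)/\dim W$, for $i=1,2$, where $W$ runs over all irreducible modules \cite{Gr,GK,Lub}. The problem addressed in this paper is whether these ratios obey an inequality like \eqref{classical}. We show that they do.

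\begin{theorem}\label{thmA}
Let $G$ be a finite group, $p$ a prime and $\rho>0$ a real number. Suppose that $\dim H^2(G,W)\leq\rho\dim W$ for every irreducible $\F_pG$-module $W$. Then every irreducible $\F_pG$-module $V$ satisfies
\[
\dim H^1(G,V)<(1+2\sqrt{\rho}\,)\dim V .
\]
\end{theorem}

The obvious approach is to apply \eqref{classical} to the largest $p$-quotient of the kernel of $G\to\GL(V)$. Passing to this kernel multiplies the number of relations by its index, so the resulting bound involves the order of the image of $G$ in $\GL(V)$. That order is not bounded in terms of $\dim V$. The content of the theorem is that it does not matter.

\subsection{Presentations of finite groups}
Write $d(G)$ for the least number of generators of $G$, and $d(I_G)$ for the least number of generators of the augmentation ideal $I_G\subset\Z G$ as a left module. One always has $d(I_G)\leq d(G)$. The difference is Gruenberg's \emph{presentation rank}; it vanishes for $p$-groups and, more generally, for soluble groups \cite{CGK,Gr}.

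\begin{theorem}\label{thmB}
Let $G$ be a finite group with a presentation on $g$ generators and $r$ relations, and put $d=d(I_G)$. If $d\geq14$, then
\[
r\ \geq\ r-g+d\ >\ d^2/4 .
\]
If $r=g$, then $d\leq 6$.
\end{theorem}

The constant $1/4$ cannot be increased, in view of Wisliceny's $p$-groups \cite{Wis}, at least by an argument that uses only cohomology. Earlier extensions of \eqref{classical} to general groups, by Wilson \cite{Wil} and Mann \cite{Man}, are in terms of the number of generators of the abelianization, and so say nothing about perfect groups; see \cite{Wil} also for soluble groups. We know of no earlier bound for $d(I_G)$ in terms of $r-g$ that is valid for all finite groups, even when $r=g$.

\begin{Remark}
Two things are not proved here. First, for $4\leq d\leq13$ we obtain only the weaker inequalities of Proposition \ref{twocases}. Second, we do not decide the old question of whether a finite group with $r=g$ can have $d(G)\geq4$ (see \cite{JR,HNO}). The ratios above cannot bound $d(G)$ in general. Indeed, by the K\"unneth formula they stay bounded on the direct powers of $\SL_2(\F_5)$, whereas $d(G)$ does not.
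\end{Remark}

\subsection{Class field towers}
The $p$-class field tower of a number field $L$ is its maximal unramified pro-$p$ extension. The usual consequence of \eqref{classical} is that this tower is infinite once the $p$-rank of the class group exceeds a constant times $\sqrt{[L:\Q]}$. Our criterion has no such dependence on $L$.

Let $K$ be a number field and $S$ a finite set of places containing the archimedean places and those above $p$. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. For a finite $G_S$-module $V$, put
\[
\Sha_S(K,V)=\ker\Big(H^1(G_S,V)\longrightarrow\prod_{v\in S}H^1(K_v,V)\Big).
\]

\begin{theorem}\label{thmC}
Let $L/K$ be a finite Galois extension unramified outside $S$. Suppose that some irreducible $\F_p[\Gal(L/K)]$-module $V$ satisfies
\[
\dim\Sha_S(K,V)\geq\big(3+2\sqrt{|S|+3}\,\big)\dim V .
\]
Then $L$ has an infinite unramified pro-$p$ extension in which all places above $S$ split completely.
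\end{theorem}

An action of a small group of order prime to $p$ has long been used to sharpen the Golod--Shafarevich criterion, by Koch and Venkov \cite{KV}, Schoof \cite{Sch}, and Kisilevsky and Labute \cite{KL}. In Theorem \ref{thmC} the Galois group is arbitrary, and its order may be divisible by $p$. A more careful count gives the following result for $\GL_2(\F_p)$.

\begin{theorem}\label{thmD}
Let $E/\Q$ be an elliptic curve without complex multiplication, of rank at least $6$. For all but finitely many primes $p$, the field $\Q(E[p])$ has an infinite $p$-class field tower.
\end{theorem}

It is known that points of $E(\Q)$ produce $p$-torsion in the class group of $\Q(E[p])$; see Sairaiji and Yamauchi \cite{SY} and Prasad and Shekhar \cite{PS}. The $p$-rank obtained in this way is bounded independently of $p$, whereas \eqref{classical} would require a $p$-rank of order $p^2$. Joshi and McLeman \cite{JM} showed that $\Q(E[n])$ has an infinite class field tower for almost all $n$ prime to a fixed integer. That density statement gives no information about prime values of $n$.

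\subsection{Overview of the argument}
Suppose that $V$ has dimension $n$, and that we are given $m$ independent cocycles with values in $V$. Together they form one cocycle with values in $U=V^m$. We try to deform it, one degree at a time, to a non-abelian cocycle with values in the units of the completed tensor algebra of $U$. At each step there is an obstruction in $H^2$, which we remove by imposing relations on the algebra.

This is the way in which Mazur \cite{Maz} bounds the number of relations in a deformation ring, except that our ring is noncommutative and carries a group action. The grading by tensor powers of $V$ is modelled on the weighted completions of Hain and Matsumoto \cite{HM}. Their setting is characteristic zero, where the group that acts is reductive. We assume no semisimplicity.

The relations have to be stable under the group, and so we need to bound the submodule that they generate. In degree $j$ the group acts through $V^{\otimes j}$, whose matrix coefficients are polynomials of degree $j$ in $n^2$ commuting variables. Hence at most $\rho\binom{n^2+j-1}{j}$ relations are needed, however large the group is. There are $mn$ generators, so the algebra is infinite dimensional once $m/n$ is large compared with $\sqrt\rho$. On the other hand, provided the $m$ cocycles stay independent on the kernel of the action on $V$, the algebra is spanned by a homomorphic image of that kernel.

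To arrange this proviso we use a theorem of Guralnick and Hoffman \cite{GH}. Through it, our results depend on the classification of finite simple groups.

\subsection{Plan of the paper}
\S\ref{notation} fixes a setting that includes both finite groups and number fields.

\S\ref{deform} constructs the algebra, and \S\ref{bound} deduces the general bound, of which Theorem \ref{thmA} is a special case.

\S\ref{finite} proves Theorem \ref{thmB}. It is not used later.

\S\ref{towers} and \S\ref{elliptic} prove Theorems \ref{thmC} and \ref{thmD}.

\section{Notation: cohomology with local conditions}\label{notation}

\subsection{General setup}
Throughout \S\S\ref{notation}--\ref{bound} we fix:
\begin{itemize}
\item[-] a profinite group $\Gamma$ and a finite quotient $H=\Gamma/N$;
\item[-] a finite, possibly empty, family of continuous homomorphisms $D_v\to\Gamma$ from profinite groups, indexed by $v\in S$;
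\item[-] a finite field $k$ of characteristic $p$, over which every irreducible representation of $H$ is absolutely irreducible.
\end{itemize}
An \emph{$H$-module} means a finite dimensional $kH$-module. Dimensions are taken over $k$, and $h^i$ denotes the dimension of $H^i$.

\begin{Definition}\label{towergroup}
The \emph{tower group} $P$ is the largest pro-$p$ quotient of $N$ in which $N\cap\gamma\,\mathrm{im}(D_v)\,\gamma^{-1}$ has trivial image for all $v\in S$ and $\gamma\in\Gamma$.
\end{Definition}

\begin{Example}\label{arith}
Let $K,S,L$ be as in Theorem \ref{thmC}. Take $\Gamma=G_S$ and $H=\Gal(L/K)$, and let $D_v$ be the absolute Galois group of $K_v$. Then $P$ is the Galois group of the maximal unramified pro-$p$ extension of $L$ in which all places above $S$ split completely.
\end{Example}

\subsection{The cone}
We impose triviality on the groups $D_v$ at the level of cochains, by the cone construction used in \cite{CHT} and \cite[Appendix B]{GV}. For an $H$-module $M$, let $C^*(-,M)$ denote continuous inhomogeneous cochains, and set
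\[
C^i_c(M)=C^i(\Gamma,M)\oplus\bigoplus_{v\in S}C^{i-1}(D_v,M),
\qquad d\big(x,(y_v)\big)=\big(dx,(x|_{D_v}-dy_v)\big).
\]
Its cohomology $H^*_c(M)$ lies in a long exact sequence
\begin{equation}\label{les}
H^1(\Gamma,M)\to\bigoplus_vH^1(D_v,M)\to H^2_c(M)\to H^2(\Gamma,M)\to\bigoplus_vH^2(D_v,M).
\end{equation}
The functor $M\mapsto C^*_c(M)$ is $k$-linear and exact. Therefore $H^2_c$ carries a short exact sequence to a sequence that is exact in the middle.

Let $\Sha(M)$ be the kernel of the first map in \eqref{les}, and put
\[
\sigma(M)=\dim\Sha(M),\qquad \omega(M)=\dim H^2_c(M).
\]
We assume that these numbers are finite, as they are in all our applications. If $S$ is empty, they are $h^1(\Gamma,M)$ and $h^2(\Gamma,M)$.

Finally, let $m(M)$ be the dimension of the image of $\Sha(M)$ under restriction to $H^1(N,M)=\Hom(N,M)$. By the inflation--restriction sequence,
\begin{equation}\label{infres}
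m(M)\geq\sigma(M)-h^1(H,M).
\end{equation}

\section{Deforming a cocycle into a graded algebra}\label{deform}

\subsection{Modules of weight $j$}
Fix a nonzero $H$-module $V$, of dimension $n$.

\begin{Definition}
Let $j\geq1$. An $H$-module \emph{has weight $j$} if it is a subquotient of a finite direct sum of copies of $V^{\otimes j}$.
\end{Definition}

A module may have several weights. The tensor product of modules of weights $i$ and $j$ has weight $i+j$.

Let $\Lambda_j$ be the image of $kH$ in $\End(V^{\otimes j})$. Every module of weight $j$ is a $\Lambda_j$-module. For an irreducible $\Lambda_j$-module $W$, let $Q_j(W)$ be its projective cover as a $\Lambda_j$-module. Define
\begin{equation}\label{rj}
r_j=\sum_W\omega(W)\dim Q_j(W),
\end{equation}
where the sum is over the isomorphism classes of irreducible $\Lambda_j$-modules.

\begin{Lemma}\label{schur}
If $\omega(W)\leq\rho\dim W$ for every irreducible $H$-module $W$, then
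\[
r_j\leq\rho\binom{n^2+j-1}{j}.
\]
\end{Lemma}

\begin{proof}
By our assumption on $k$, the regular module $\Lambda_j$ is isomorphic to $\bigoplus_WQ_j(W)^{\dim W}$. Hence $r_j\leq\rho\dim\Lambda_j$. Now $\Lambda_j$ is spanned by elements of the form $\phi^{\otimes j}\in\End(V)^{\otimes j}$. These are invariant under permutations of the factors. The space of invariant tensors has a basis of orbit sums, so it has dimension $\binom{n^2+j-1}{j}$ in every characteristic.
\end{proof}

The next lemma shows that $r_j$ relations suffice to remove an obstruction of weight $j$.

\begin{Lemma}\label{kill}
Let $M$ have weight $j$, and let $o\in H^2_c(M)$. There is a submodule $R\subset M$ with $\dim R\leq r_j$ such that $o$ maps to zero in $H^2_c(M/R)$.
\end{Lemma}

\begin{proof}
Choose a minimal submodule $R$ such that $o$ is the image of some $o'\in H^2_c(R)$. Then $o$ maps to zero in $H^2_c(M/R)$.

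Let $W$ be irreducible. We claim that the linear map
\[
\Hom_H(R,W)\longrightarrow H^2_c(W),\qquad f\mapsto f_*o',
\]
is injective. Indeed, a nonzero $f$ is surjective, so if $f_*o'=0$ then $o'$ comes from $H^2_c(\ker f)$. This contradicts the minimality of $R$.

Thus $W$ occurs at most $\omega(W)$ times in the largest semisimple quotient of $R$. It follows that the $\Lambda_j$-module $R$ is a quotient of $\bigoplus_WQ_j(W)^{\omega(W)}$.
\end{proof}

\subsection{The main inequality}

\begin{Proposition}\label{main}
Let $\mathcal W$ be a set of pairwise non-isomorphic irreducible $H$-modules, and for each $W\in\mathcal W$ let $j(W)\geq1$ be a weight of $W$. Suppose that the tower group $P$ is finite. Then
\begin{equation}\label{mainineq}
1-\sum_{W\in\mathcal W}m(W)\,(\dim W)\,t^{j(W)}+\sum_{j\geq2}r_jt^j>0
\end{equation}
for every real $t>0$ at which the last series converges.
\end{Proposition}

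The proof occupies the rest of this section.

\subsection{The generators}\label{generators}
For each $W\in\mathcal W$, choose $m(W)$ cocycles $\Gamma\to W$ whose classes lie in $\Sha(W)$ and whose restrictions to $N$ are linearly independent. Together they define a cocycle
\[
u:\Gamma\longrightarrow U:=\bigoplus_{W\in\mathcal W}W^{m(W)}.
\]

We claim that $u(N)$ spans $U$. The restriction of a cocycle to $N$ is a $\Gamma$-equivariant homomorphism, so the span is a submodule. If it were proper, it would be killed by a nonzero $H$-map $U\to W$ for some $W\in\mathcal W$. Such a map is a nontrivial linear combination of the $m(W)$ projections, because $\End_H(W)=k$. This contradicts linear independence.

Grade $U=\bigoplus_{j\geq1}U_j$ by placing $W^{m(W)}$ in degree $j(W)$, and write $u=\sum u_j$ accordingly. Let $T$ be the tensor algebra of $U$, with the induced grading and action of $H$. Each $T_j$, for $j\geq1$, has weight $j$. For any graded algebra $B$, we write $B_+$ for the ideal spanned by the elements of positive degree.

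\subsection{Lifting by one degree}\label{lifting}
Let $B$ be a finite dimensional quotient of $T$ by an $H$-stable graded ideal contained in $T_+$. Then $1+B_+$ is a finite $p$-group on which $\Gamma$ acts through $H$.

\begin{Definition}
A \emph{framed cocycle} in $B$ consists of a continuous map $c:\Gamma\to1+B_+$ and elements $b_v\in1+B_+$, for $v\in S$, such that
\[
c(gh)=c(g)\cdot g\,c(h)\quad(g,h\in\Gamma),\qquad
c(g)=b_v^{-1}\cdot g\,b_v\quad(g\in D_v).
\]
\end{Definition}

\begin{Lemma}\label{induction}
There are $H$-stable graded ideals $0=I^{(0)}=I^{(1)}\subset I^{(2)}\subset\cdots$ of $T$, all contained in $T_+^2$, with the following properties.
\begin{itemize}
\item[(a)] For $j\geq2$, the ideal $I^{(j)}$ is generated by $I^{(j-1)}$ and at most $r_j$ elements of degree $j$.
\item[(b)] The algebra $B^{(j)}=T/(I^{(j)}+T_{>j})$ admits a framed cocycle $(c,b_v)$ such that the image of $c-1$ in
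\[
B^{(j)}_+/(B^{(j)}_+)^2=U_1\oplus\dots\oplus U_j
\]
is $u_1+\dots+u_j$.
\end{itemize}
\end{Lemma}

\begin{proof}
We use induction on $j$, starting from $B^{(0)}=k$. Suppose that $I^{(j-1)}$ and a framed cocycle in $B^{(j-1)}$ have been constructed. Put
\[
\widetilde B=T/(I^{(j-1)}+T_{>j}).
\]
Its part of degree $j$ is $M\oplus U_j$, where $M$ is the image of $T_j\cap T_+^2$. The module $M$ has weight $j$, and it is zero if $j=1$. The map $x\mapsto1+x$ identifies $M\oplus U_j$ with a central subgroup of $1+\widetilde B_+$, and the quotient is $1+B^{(j-1)}_+$.

Lift the given framed cocycle to $(\tilde c,\tilde b_v)$ by taking all components of degree $j$ to be zero. Define $a(g,h)$ and $e_v(g)$, of degree $j$, by
\begin{align*}
\tilde c(g)\cdot g\,\tilde c(h)&=(1+a(g,h))\,\tilde c(gh)&&(g,h\in\Gamma),\\
\tilde c(g)&=(1+e_v(g))\,\tilde b_v^{-1}\cdot g\,\tilde b_v&&(g\in D_v).
\end{align*}
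Projection to $U_j$ is an equivariant homomorphism $1+\widetilde B_+\to U_j$, and it kills every $\tilde c(g)$ and $\tilde b_v$. So $a$ and $e_v$ take values in $M$. Associativity gives $da=0$. Since $g\mapsto\tilde b_v^{-1}\cdot g\,\tilde b_v$ is a cocycle, we also have $a|_{D_v}=de_v$. Thus $(a,(e_v))$ is a cocycle in $C^2_c(M)$.

Apply Lemma \ref{kill} to its class, obtaining a submodule $R\subset M$. Let $I^{(j)}$ be generated by $I^{(j-1)}$ and lifts to $T_j\cap T_+^2$ of a basis of $R$. This ideal is $H$-stable and satisfies (a), and $B^{(j)}=\widetilde B/R$.

By the choice of $R$, there is an element $(x,(y_v))\in C^1_c(M/R)$ with
\[
a=dx,\qquad e_v=x|_{D_v}-dy_v\qquad\text{modulo }R.
\]
Choose also $w_v\in U_j$ with $u_j|_{D_v}=dw_v$; this is possible because the class of $u_j$ lies in $\Sha(U_j)$. In $B^{(j)}$, set
\[
c(g)=\big(1+u_j(g)-x(g)\big)\,\tilde c(g),\qquad
b_v=(1+w_v-y_v)\,\tilde b_v .
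\]
Replacing $(\tilde c,\tilde b_v)$ by $(c,b_v)$ changes $a$ into $a+du_j-dx=0$. It changes $e_v$ into $e_v+(u_j-x)|_{D_v}-d(w_v-y_v)=0$. So $(c,b_v)$ is a framed cocycle. The $U_j$-component of $c$ is $u_j$, which gives (b).
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Fix $j$, and let $(c,b_v)$ be the framed cocycle in $B=B^{(j)}$. As $N$ acts trivially on $B$, the restriction $c|_N$ is a homomorphism to a finite $p$-group. It is trivial on $N\cap\mathrm{im}(D_v)$. For $\gamma\in\Gamma$ and $\nu\in N$, the cocycle identity gives
\[
c(\gamma\nu\gamma^{-1})=c(\gamma)\cdot\gamma\,c(\nu)\cdot c(\gamma)^{-1},
\]
so the kernel of $c|_N$ is normal in $\Gamma$. Therefore $c|_N$ factors through $P$.

By \S\ref{generators} and Lemma \ref{induction}(b), the elements $c(\nu)-1$ span $B_+/B_+^2$. As $B_+$ is nilpotent, they generate $B$ as an algebra. The linear span of the group $c(N)$ is a subalgebra containing them, so it is all of $B$. Hence
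\[
\dim B^{(j)}\leq|P|\qquad\text{for every }j .
\]

Let $A=T/\bigcup_jI^{(j)}$. Then $A/A_{>j}=B^{(j)}$, so $A$ is finite dimensional. We finish with the usual count of Golod and Shafarevich. Let $Y$ be the graded vector space spanned by the relations in Lemma \ref{induction}(a). There is an exact sequence of graded $A$-modules
\[
A\otimes Y\longrightarrow A\otimes U\longrightarrow A\longrightarrow k\longrightarrow0 .
\]
Writing $X(t)=\sum_i(\dim X_i)\,t^i$ for a graded vector space $X$, we deduce that
\[
A(t)\,\big(1-U(t)+Y(t)\big)\geq1
\]
coefficient by coefficient. Here $A(t)$ and $U(t)$ are polynomials and $\dim Y_j\leq r_j$. So we may evaluate at any $t>0$ for which $\sum r_jt^j$ converges, and \eqref{mainineq} follows. \qed

\section{The bound for an irreducible module}\label{bound}

We shall use the following theorem of Guralnick and Hoffman \cite{GH}: \emph{if $V$ is a faithful irreducible module for a finite group $H$, then}
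\begin{equation}\label{GHbound}
h^1(H,V)\leq\tfrac12\dim V .
\end{equation}

\begin{theorem}\label{general}
In the setting of \S\ref{notation}, suppose that $P$ is finite. Let $\rho>0$ be such that $\omega(W)\leq\rho\dim W$ for every irreducible $H$-module $W$. Then every irreducible $H$-module $V$ satisfies
\[
\frac{\sigma(V)}{\dim V}<
\begin{cases}
1+2\sqrt\rho&\text{if }\dim V=1,\\[2pt]
1+\sqrt{5\rho/2}&\text{if }\dim V\geq2.
\end{cases}
\]
In particular, $\sigma(V)<(1+2\sqrt\rho\,)\dim V$ in both cases.
\end{theorem}

\begin{proof}
Let $N'\supset N$ be the kernel of the action of $\Gamma$ on $V$, and let $P'$ be the corresponding tower group. The image of $N$ in $P'$ has finite index and is a quotient of $P$, so $P'$ is finite. The numbers $\sigma$ and $\omega$ do not depend on $H$. We may therefore replace $H$ by $\Gamma/N'$, and suppose that $V$ is faithful.

Write $n=\dim V$ and $m=m(V)$. Apply Proposition \ref{main} with $\mathcal W=\{V\}$, $j(V)=1$ and $t=z/n^2$, where $z>0$. By Lemma \ref{schur},
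\begin{equation}\label{scaled}
\frac mn<\frac1z+\rho\sum_{j\geq2}a_jz^{j-1},
\qquad a_j=n^{-2j}\binom{n^2+j-1}{j},
\end{equation}
whenever the series converges.

If $n=1$, then every $a_j$ equals $1$. Taking $1/z=1+\sqrt\rho$ in \eqref{scaled}, we get
\[
m<\frac1z+\frac{\rho z}{1-z}=1+2\sqrt\rho .
\]
In this case $|H|$ is prime to $p$, so $\sigma(V)=m$.

If $n\geq2$, then $a_2=\frac12(1+n^{-2})\leq\frac58$. Moreover, for $j\geq2$,
\[
\frac{a_{j+1}}{a_j}=\frac{n^2+j}{n^2(j+1)}\leq\frac{4+j}{4(j+1)}\leq\frac12 .
\]
Taking $1/z=\frac12+\sqrt{5\rho/8}$ in \eqref{scaled}, we get
\[
\frac mn<\frac1z+\frac{5\rho}8\cdot\frac{z}{1-z/2}=\frac12+\sqrt{5\rho/2}.
\]
Finally, $\sigma(V)\leq m+n/2$ by \eqref{infres} and \eqref{GHbound}.
\end{proof}

\begin{Remark}\label{scalars}
Let $W_0$ be an irreducible $\F_pH$-module. Then $W_0\otimes k$ is a direct sum of irreducible modules that are conjugate under $\Gal(k/\F_p)$, and every irreducible $kH$-module arises as such a summand. Conjugate modules have cohomology groups of the same dimensions. So the ratios $\sigma/\dim$ and $\omega/\dim$ are the same for $W_0$, computed over $\F_p$, as for each summand.
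\end{Remark}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\Gamma=H=G$ and $S=\emptyset$, and let $k$ be a finite splitting field. The tower group is trivial. Now apply Theorem \ref{general} and Remark \ref{scalars}.
\end{proof}

\section{Generators and relations of finite groups}\label{finite}

\subsection{Setup}
Let $G\neq1$ be a finite group with a presentation on $g$ generators and $r$ relations. Put
\[
\chi=r-g+1,\qquad d=d(I_G).
\]
Since $G$ is finite, $\chi\geq1$. For a finite dimensional representation $W$ of $G$ over a field, the presentation complex has cochain complex $W\to W^g\to W^r$. This computes $H^0(G,W)$ and $H^1(G,W)$, and its $H^2$ contains $H^2(G,W)$. Hence
\begin{equation}\label{euler}
h^0(G,W)-h^1(G,W)+h^2(G,W)\leq\chi\dim W .
\end{equation}

Define
\[
\mu=\max_{p,\,W}\ \frac{h^1(G,W)-h^0(G,W)}{\dim W},
\]
where $p$ runs over the primes dividing $|G|$, and $W$ over the irreducible modules over a finite splitting field of characteristic $p$. By Cossey, Gruenberg and Kov\'acs \cite{CGK} (see also \cite{Gr}), $d$ is the maximum of $\lceil\dim\Hom_G(I_G,W)/\dim W\rceil$ over the same $p$ and $W$. As $\Hom_G(I_G,W)$ is the space of $1$-cocycles, this says that
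\begin{equation}\label{dformula}
d=1+\lceil\mu\rceil .
\end{equation}
Fix a prime $p$, a field $k$ and a module $V$ at which the maximum $\mu$ is attained.

\begin{Proposition}\label{twocases}
\begin{itemize}
\item[(a)] If $\dim V=1$, then $d<2+2\sqrt\chi$.
\item[(b)] If $\dim V\geq2$ and $d\geq5$, then $\chi>\frac25(d-3)^2-(d-2)$.
\end{itemize}
\end{Proposition}

\subsection{Modules of dimension at least two}
We prove (b). By \eqref{euler}, the hypothesis of Theorem \ref{general} holds for $\Gamma=H=G$ and $S=\emptyset$, with $\rho=\chi+\mu$. Since $h^0(G,V)=0$, that theorem gives
\[
\mu<1+\sqrt{5(\chi+\mu)/2}.
\]
By \eqref{dformula} we have $\mu>d-2\geq3$. Hence $\chi>\frac25(\mu-1)^2-\mu$. The right side is an increasing function of $\mu$ for $\mu\geq9/4$, and (b) follows. \qed

\subsection{Modules of dimension one}
In case (a), $G$ acts on $V$ through a cyclic group of order prime to $p$. Here one loses less by arguing directly with an equivariant presentation, as Koch and Venkov \cite{KV} do for a group of order $2$. We need the weighted form of Vinberg's inequality (\cite{Vi}; see \cite[\S2]{Er}):
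\begin{quote}
Give the variables $x_i$ positive integer weights $w_i$. Let $f_l$ be finitely many noncommutative power series in the $x_i$, and suppose that every monomial of $f_l$ has weight at least $w'_l\geq1$. If the quotient of $k\langle\!\langle x_1,\dots,x_a\rangle\!\rangle$ by the closed ideal generated by the $f_l$ is finite dimensional, then $1-\sum_it^{w_i}+\sum_lt^{w'_l}>0$ for $0<t<1$.
\end{quote}

Let $\psi:G\to k^\times$ be the character of $V$, let $e$ be its order, and let $N$ be its kernel. Let $P$ be the largest $p$-quotient of $N$. By the Schur--Zassenhaus theorem, the outer action of $\Delta=G/N$ on $P$ lifts to an action. The algebra $k\Delta$ is semisimple, and all its irreducible modules are powers of $\psi$. So $kP$ has a minimal presentation, as a quotient of a power series algebra, in which the generators and relations are eigenvectors of $\Delta$. They form bases of $H_1(P,k)$ and $H_2(P,k)$ respectively, and the relations have no constant or linear terms.

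The kernel of $N\to P$ has no quotient of order $p$. Therefore $H_1(N,k)\to H_1(P,k)$ is bijective and $H_2(N,k)\to H_2(P,k)$ is surjective. The multiplicity of $\psi^w$ in $H_i(N,k)$ is $h^i(\psi^w):=h^i(G,\psi^w)$. So there are $h^1(\psi^w)$ generators, and at most $h^2(\psi^w)$ relations, with character $\psi^w$.

For $1\leq w\leq e$, give weight $w$ to the generators with character $\psi^w$. In a relation with character $\psi^w$, every monomial has weight at least $2$ and congruent to $w$ modulo $e$. Its weight is thus at least $w$ if $w\geq2$, and at least $e+1$ if $w=1$. Vinberg's inequality gives, for $0<t<1$,
\[
0<1-h^1(\psi)\,t+\sum_{w=2}^e\big(h^2(\psi^w)-h^1(\psi^w)\big)t^w+h^2(\psi)\,t^{e+1}.
\]
Now $h^1(\psi)=\mu+h^0(\psi)$ and $\sum_{w=1}^eh^0(\psi^w)t^w=t^e$. Using \eqref{euler}, we see that the right side is at most
\[
1-\mu t-t^e+\mu t^{e+1}+\chi\sum_{w=2}^{e+1}t^w
=(1-t^e)\Big(1-\mu t+\frac{\chi t^2}{1-t}\Big).
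\]
This holds for $e=1$ as well. Taking $1/t=1+\sqrt\chi$, we get $\mu<1+2\sqrt\chi$. Since $\mu$ is an integer in this case, $d=\mu+1$, and (a) follows. \qed

\subsection{Proof of Theorem \ref{thmB}}
We may assume that $G\neq1$. Suppose that $d\geq14$, and put $x=d-2\geq12$. Then
\[
\tfrac25(x-1)^2-x-\tfrac14x^2=\tfrac3{20}\,x(x-12)+\tfrac25>0 .
\]
So in both cases of Proposition \ref{twocases} we have $\chi>(d-2)^2/4$. This is the inequality $r-g+d>d^2/4$. Also $g\geq d(G)\geq d$, so $r\geq r-g+d$.

Now suppose that $r=g$, so that $\chi=1$. In case (a) we get $d\leq3$. In the other case, $d\geq7$ would give $\chi>\frac25\cdot16-5>1$. Hence $d\leq6$. \qed

\section{Class field towers}\label{towers}

We return to the situation of Example \ref{arith}, so that $\Sha(M)=\Sha_S(K,M)$. For an $H$-module $M$, write $M'=\Hom_\Z(M,\mu_p)$. It is a $k$-vector space of the same dimension as $M$.

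\begin{Lemma}\label{PT}
For every $H$-module $M$,
\[
\omega(M)=\sigma(M)-h^0(G_S,M)+h^0(G_S,M')+\sum_{v\in S}h^0(K_v,M).
\]
At the archimedean places, $h^0$ refers to ordinary cohomology. In particular,
\[
\omega(M)\leq\sigma(M)+(|S|+1)\dim M .
\]
\end{Lemma}

\begin{proof}
The Poitou--Tate sequence \cite[(8.6.10)]{NSW} contains the exact sequence
\begin{multline*}
H^1(G_S,M)\to\bigoplus_{v\in S}H^1(K_v,M)\to H^1(G_S,M')^\vee\\
\to H^2(G_S,M)\to\bigoplus_{v\in S}H^2(K_v,M).
\end{multline*}
Its first and last maps are those of \eqref{les}, so $\omega(M)=h^1(G_S,M')$.

The group $\Sha(M)$ is the Selmer group for the local conditions that are zero at $S$ and unramified elsewhere. Its dual Selmer group is $H^1(G_S,M')$. For these conditions the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} reads
\[
\frac{|\Sha(M)|}{|H^1(G_S,M')|}
=\frac{|H^0(G_S,M)|}{|H^0(G_S,M')|}\prod_{v\in S}\frac1{|H^0(K_v,M)|}.
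\]
Taking logarithms to the base $|k|$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $P$ is finite. Let $\mu$ be the maximum of $\sigma(W)/\dim W$ over the irreducible $H$-modules $W$. By Remark \ref{scalars} and the hypothesis,
\[
\mu\geq3+2\sqrt{|S|+3}.
\]
By Lemma \ref{PT}, Theorem \ref{general} applies with $\rho=\mu+|S|+1$. It gives $(\mu-1)^2<4(\mu+|S|+1)$, that is, $(\mu-3)^2<4(|S|+3)$. This is a contradiction.
\end{proof}

\section{Division fields of elliptic curves}\label{elliptic}

Applied directly to $E[p]$, Theorem \ref{thmC} would need a rank that grows with the number of bad primes. To avoid this we use generators of several weights in Proposition \ref{main}, and we compute the local terms of Lemma \ref{PT} in low weights. Theorem \ref{thmC} is needed only to control the high weights.

\subsection{Setup}
Let $E/\Q$ be an elliptic curve without complex multiplication. In this section ``$p$ is large'' means that $p$ exceeds a bound depending only on $E$. We take $K=\Q$, $L=\Q(E[p])$ and $V=E[p]$. The set $S$ consists of $p$, $\infty$ and the primes of bad reduction.

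For large $p$, the cardinality $|S|$ is independent of $p$, and $H=\GL_2(\F_p)$ by Serre's theorem \cite{Se}. We may take $k=\F_p$.

\begin{Lemma}\label{kummer}
For large $p$, we have $\sigma(V)\geq\mathrm{rank}\,E(\Q)-2$.
\end{Lemma}

\begin{proof}
The Kummer map embeds the kernel of
\[
E(\Q)/p\longrightarrow\bigoplus_{v\in S}E(\Q_v)/p
\]
into $\Sha(V)$. For odd $p$ we have $E(\R)/p=0$. If $\ell$ is a bad prime, then $E(\Q_\ell)$ is the product of $\Z_\ell$ and a finite group, so $E(\Q_\ell)/p=0$ for large $p$. Finally, $E(\Q_p)/p$ has dimension $1+\dim E(\Q_p)[p]$. By the Weil pairing this is at most $2$ for odd $p$.
\end{proof}

Theorem \ref{thmD} therefore follows from the next statement.

\begin{Proposition}\label{fine}
If $p$ is large and $\sigma(V)\geq4$, then the tower group $P$ is infinite.
\end{Proposition}

Put $\rho=|S|+4+2\sqrt{|S|+3}$, and fix an integer $J\geq2$ such that
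\begin{equation}\label{tail}
\rho\sum_{j>J}\binom{j+3}{3}5^{-j}<\frac1{30}.
\end{equation}
Both $\rho$ and $J$ depend only on $E$. We may thus assume that $p>J+1$.

\subsection{The modules of low weight}
For $a,b\geq0$, put $W_{a,b}=\Sym^aV\otimes(\det V)^{\otimes b}$. Let
\[
\mathcal W=\{W_{a,b}:1\leq a+2b\leq J\},\qquad j(W_{a,b})=a+2b.
\]
Since $p>J+1$, these modules are irreducible and pairwise non-isomorphic. For $1\leq j\leq J$, the Clebsch--Gordan rule shows that $V^{\otimes j}$ is a direct sum of the $W_{a,b}$ with $a+2b=j$, and that each of them occurs. In particular $\Lambda_j$ is semisimple, and
\begin{equation}\label{lowr}
r_j=\sum_{a+2b=j}(a+1)\,\omega(W_{a,b})\qquad(2\leq j\leq J).
\end{equation}
The centre of $H$ has order prime to $p$, and it acts on each $W\in\mathcal W$ by a nontrivial character. Hence $H^0(H,W)=H^1(H,W)=0$, and so $m(W)=\sigma(W)$.

\begin{Lemma}\label{local}
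Let $p$ be large and let $W=W_{a,b}\in\mathcal W$. Then:
\begin{itemize}
\item[(i)] $h^0(G_S,W')$ is $1$ if $(a,b)=(0,1)$, and $0$ otherwise;
\item[(ii)] $h^0(\R,W)$ is $\frac12(a+1)$ for odd $a$, and $\frac12\big(a+1+(-1)^b\big)$ for even $a$;
\item[(iii)] $h^0(\Q_p,W)$ is at most $1$, and it is $0$ if $b>0$;
\item[(iv)] $h^0(\Q_\ell,W)=0$ for every bad prime $\ell$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (i) holds because $\det V\cong\mu_p$. Part (ii) holds because complex conjugation has eigenvalues $1$ and $-1$ on $V$. Put $j=a+2b$.

For (iii), we use the description of the action of inertia at $p$ in \cite[\S1.11]{Se}. If the reduction is ordinary, the characters of inertia on $V$ are $1$ and the cyclotomic character $\varepsilon$, which has order $p-1$. On $W$ they are $\varepsilon^{i+b}$ for $0\leq i\leq a$. Since $i+b\leq J<p-1$, such a character is trivial only when $i=b=0$.

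If the reduction is supersingular, the characters on $V\otimes\overline\F_p$ are $\theta$ and $\theta^p$, where $\theta$ has order $p^2-1$. On $W$ they have the form $\theta^{i+p(j-i)}$ with $0\leq i\leq j$. The exponent lies between $1$ and $pJ<p^2-1$, so none of them is trivial.

For (iv), fix a finite extension $F/\Q_\ell$ over which $E$ has good or split multiplicative reduction. Let $q$ be the size of its residue field. It is enough to show that $H^0(F,W)=0$.

In the good case, let $\alpha,\beta$ be the Frobenius eigenvalues, which have complex absolute value $\sqrt q$. The product $\prod_{i=0}^j(1-\alpha^i\beta^{j-i})$ is a nonzero integer. If $p$ does not divide it, then Frobenius fixes no nonzero vector of $V^{\otimes j}$.

In the multiplicative case, suppose that $p$ does not divide the valuation of the Tate parameter. Then inertia acts on $V$ through a nontrivial unipotent group, with fixed line $\mu_p$. As $a<p$, the inertia invariants of $W$ form the line $\mu_p^{\otimes(a+b)}$. Frobenius acts on this line by $q^{a+b}$. Since $1\leq a+b\leq J$, this is not $1$ modulo $p$ when $p$ is large.
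\end{proof}

\subsection{Proof of Proposition \ref{fine}}
Suppose that $P$ is finite. By Theorem \ref{thmC}, every irreducible $H$-module $W$ has $\sigma(W)<(3+2\sqrt{|S|+3}\,)\dim W$. So $\omega(W)\leq\rho\dim W$, by Lemma \ref{PT}. By Lemma \ref{schur} and \eqref{tail},
\[
\sum_{j>J}r_j5^{-j}<\frac1{30}.
\]
Apply Proposition \ref{main} to $\mathcal W$ with $t=1/5$. Using \eqref{lowr} and $\sigma(V)\geq4$, we obtain
\begin{equation}\label{final}
1-8t+\sum_{2\leq a+2b\leq J}(a+1)\big(\omega(W_{a,b})-\sigma(W_{a,b})\big)t^{a+2b}>-\frac1{30}.
\end{equation}

By Lemma \ref{PT}, the difference $\omega(W_{a,b})-\sigma(W_{a,b})$ is the sum of the terms listed in Lemma \ref{local}. The bounds given there are nonnegative, so we may sum them over all $a,b$ with $a+2b\geq2$. The terms (i) contribute $t^2$, and the terms (iv) contribute nothing. The terms (iii) contribute at most
\[
\sum_{a\geq2}(a+1)t^a=\frac1{(1-t)^2}-1-2t .
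\]
For the terms (ii) we use the identities
\[
\sum_{a,b\geq0}(a+1)^2t^{a+2b}=\frac1{(1-t)^4},\qquad
\sum_{\substack{a,b\geq0\\ a\text{ even}}}(-1)^b(a+1)t^{a+2b}=\frac1{(1-t^2)^2}.
\]
After removing the weights $0$ and $1$, these show that the terms (ii) contribute at most
\[
\frac1{2(1-t)^4}+\frac1{2(1-t^2)^2}-1-2t .
\]
At $t=1/5$, the left side of \eqref{final} is therefore at most
\[
1-\frac85+\frac1{25}+\Big(\frac{25}{16}-\frac75\Big)
+\Big(\frac{625}{512}+\frac{625}{1152}-\frac75\Big)
=-0.0342\ldots<-\frac1{30}.
\]
This contradicts \eqref{final}, and completes the proof of Proposition \ref{fine} and of Theorem \ref{thmD}. \qed

\begin{Remark}
The proof of Lemma \ref{kummer} shows that rank $5$ is enough at every large prime $p$ with $E(\Q_p)[p]=0$.
\end{Remark}

\end{document}
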